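\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\DeclareMathOperator{\QF}{QF}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gal}{Gal}
\def\un{{\rm un}}
\def\perf{{\rm perf}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\let\epsilon\varepsilon
\let\phi=\varphi

\begin{document}

\title{Inseparable local monomialization in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In this paper we prove that every dominant morphism of varieties in positive characteristic becomes monomial along a valuation after purely inseparable alterations of its source and target. No assumption is made on the dimension, on the valuation or on the ramification.

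In characteristic zero, Cutkosky's local monomialization theorem (\cite{C}, \cite{C2}) says that, after blowing up source and target, a dominant morphism is given at the center of a valuation by monomials multiplied by units. In characteristic $p>0$ the same is known for generically finite maps of surfaces when the extension of valuations has no defect (\cite{CP}, \cite{C3}). It is false in general. In \cite{C4}, Cutkosky constructs a separable map of planes and a valuation along which no map between regular birational models is monomial; further pathologies are found in \cite{C5}. This leaves open, in characteristic $p$, the problem from which \cite{C4} starts: which simple local form can be given to every morphism, and by which modifications?

We show that the monomial form can be kept, provided that finite purely inseparable extensions of the function fields are allowed among the modifications. Such extensions do not change Galois groups, so the separable degree and the wild inertia of the morphism are still present in its monomial form. (If separable extensions were allowed, as for the alterations of \cite{dJ}, a generically finite morphism could simply be split.) Along a valuation of rank one we obtain a form which is simpler than what birational modifications can achieve in characteristic zero.

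\subsection{Inseparable Local Monomialization.}

Suppose that $k$ is a field of characteristic $p>0$, that $K\subset K^*$ are algebraic function fields over $k$, and that $\nu$ is a valuation of $K^*$ which is trivial on $k$. The extension $K^*/K$ may be transcendental. Let $R$ and $S$ be algebraic local rings of $K$ and $K^*$ which are dominated by $\nu$. They need not be regular. Our terminology is explained in Section \ref{SecNot}.

\begin{Definition}
An extension $R'\rightarrow S'$ of regular local rings of dimensions $m\le n$, with $S'$ dominating $R'$, is monomial if there are regular parameters $x_1,\ldots,x_m$ in $R'$ and $y_1,\ldots,y_n$ in $S'$, units $\delta_i\in S'$ and a matrix $(a_{ij})$ of natural numbers of rank $m$ such that
\begin{equation}\label{eqMon}
x_i=\delta_i\prod_{j=1}^ny_j^{a_{ij}}\quad\mbox{for }1\le i\le m.
\end{equation}
\end{Definition}

\begin{Definition}
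An inseparable local monomialization of $(R,S)$ along $\nu$ is a monomial extension $R'\rightarrow S'$ in which $R'$ and $S'$ are algebraic local rings of finite purely inseparable extensions of $K$ and $K^*$ respectively, $R'$ dominates $R$, $S'$ dominates $S$, and the unique extension of $\nu$ dominates $S'$.
\end{Definition}

When both field extensions are trivial, this is the weak local monomialization of \cite{C4}. We prove the following two theorems in Section \ref{SecMon}.

\begin{Theorem}\label{ThmA} (Inseparable local monomialization)
An inseparable local monomialization $R'\rightarrow S'$ of $(R,S)$ along $\nu$ always exists. It can be chosen so that finitely many prescribed nonzero elements of $K$ (respectively of $K^*$) are units of $R'$ (respectively of $S'$) times Laurent monomials in the $x_i$ (respectively in the $y_j$).
\end{Theorem}

\begin{Theorem}\label{ThmB} (Normal form in rank one)
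If $\nu$ has rank one, then in Theorem \ref{ThmA} the equations (\ref{eqMon}) can be taken to be
\begin{equation}\label{eqDiag}
x_1=\delta_1y_1^{e_1},\quad\ldots,\quad x_{m-1}=\delta_{m-1}y_{m-1}^{e_{m-1}},\quad x_m=\delta_m(y_my_{m+1}\cdots y_n)^{e_m}
\end{equation}
with positive integers $e_i$. In particular, $S'$ is flat over $R'$. If $K^*/K$ is finite, then $m=n$, we have $x_i=\delta_iy_i^{e_i}$ for all $i$, and $S'$ lies over $R'$.
\end{Theorem}

By \cite{C4}, the purely inseparable extensions cannot be omitted from Theorem \ref{ThmA}, even for surfaces. The last assertion of Theorem \ref{ThmB} is a simultaneous resolution: a regular local ring lies over a regular local ring. Abhyankar showed that this cannot in general be achieved birationally, even in characteristic zero (Theorem 12 \cite{Ab}). In Section \ref{SecEx} we monomialize the example of \cite{C4} explicitly, and we show that Theorem \ref{ThmB} fails in rank two.

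For $K=k$, the first assertion of Theorem \ref{ThmA} is Temkin's inseparable local uniformization \cite{T2}, which is the closest earlier result. We do not use it, and so we obtain another proof of it. For valuations of rank one, Temkin also shows that after a single purely inseparable base change, finitely many finite extensions have compatible toroidal models (Theorem 4.1.1 \cite{T2}). He leaves the case of higher rank open. We prove the following theorem in every rank. Its additional feature, that the center is a torus fixed point, is what leads to a monomial form for all of the parameters.

\begin{Theorem}\label{ThmC} (Simultaneous toric models)
Suppose that $k$ is perfect, that $L_1,\ldots,L_s$ are finite extensions of $K$ in an algebraic closure $\overline K$, and that $\nu$ is a $k$-valuation of $\overline K$ which dominates $R$. Then there are a finite purely inseparable extension $K'$ of $K$ and a normal algebraic local ring $A$ of $K'$, dominating $R$ and dominated by $\nu$, with the following property. The ring $A$, and the local rings of the $L_jK'$ which lie over $A$ and are dominated by $\nu$, each have the same strict henselization as the local ring of the torus fixed point of a normal affine toric variety over a field.
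\end{Theorem}

Finitely many monomial forms suffice for all valuations.

\begin{Corollary}\label{CorD}
Suppose that $k$ is perfect and $X\rightarrow Y$ is a dominant morphism of $k$-varieties. Then there are finitely many commutative diagrams of dominant morphisms
$$
\begin{array}{ccc}
X_l&\rightarrow&Y_l\\
\downarrow&&\downarrow\\
X&\rightarrow&Y
\end{array}
$$
with the following properties. The $X_l$ and $Y_l$ are nonsingular affine varieties, and the vertical arrows induce finite purely inseparable extensions of function fields. Equations (\ref{eqMon}) hold on $X_l$, where the $x_i$ and the $y_j$ are functions with everywhere independent differentials on $Y_l$ and $X_l$ respectively. Every $k$-valuation of $k(X)$ with a center on $X$ has a center on some $X_l$.
\end{Corollary}

We do not prove that $R\rightarrow R'$ and $S\rightarrow S'$ can be factored into monoidal transforms and purely inseparable extensions when $R$ and $S$ are regular. Also, in Theorems \ref{ThmA} and \ref{ThmB} the field $\QF(S')$ may be larger than the compositum of $K^*$ and $\QF(R')$.

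The proof fibers by curves in directions where the valuation has transcendence defect, a scheme which comes from \cite{KK2} and \cite{T2}. It rests on two theorems of Kuhlmann, recalled in Section \ref{SecNot}. In \cite{T2} the valuation is placed in a disc in the fiber. We place it instead on a circle inside this disc. A wild map of discs is given by a series with many terms, but on a well chosen circle one term dominates. Doing this in every fiber produces toric models on which all coordinates transform monomially. In general these models cannot be desingularized torically while keeping the center of $\nu$ at a torus fixed point. This becomes possible after extracting $p$-power roots of monomials, because ${\rm SL}_n(\ZZ[1/p])$ is dense in ${\rm SL}_n(\RR)$. The same density gives (\ref{eqDiag}).

\section{Notation and Preliminaries}\label{SecNot}

Until the last subsection of Section \ref{SecMon}, the field $k$ is perfect. We fix an algebraically closed field $\Omega$ of finite transcendence degree over $k$ and a valuation $\nu$ of $\Omega$ which is trivial on $k$. Apart from completions and residue fields, all fields lie between $k$ and $\Omega$. We write $\overline E$ and $E^{\perf}$ for the algebraic and perfect closures of $E$.

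\subsection{Local algebra}
A local ring of $E$ is a local domain $A$, not necessarily Noetherian, with quotient field $\QF(A)=E$. Its maximal ideal is $m_A$. It is algebraic if it is essentially of finite type over $k$, and then
\begin{equation}\label{eqDim}
\dim A=\trdeg_kE-\trdeg_kA/m_A.
\end{equation}
A local ring $A'$ dominates $A$ if $A\subset A'$ and $m_{A'}\cap A=m_A$. A local ring of an algebraic extension $E'$ of $E$ lies over $A$ if it is a localization at a maximal ideal of the integral closure of $A$ in $E'$. By \emph{the localization} of a subring of the valuation ring of $\nu$ we mean its localization at the ideal of elements of positive value.

\begin{Theorem}\label{ThmZMT} (Zariski's Main Theorem)
Suppose that $A$ and $A'$ are normal algebraic local rings, $A'$ dominates $A$, the extensions of quotient fields and of residue fields are algebraic, and $m_AA'$ is $m_{A'}$-primary. Then $A'$ lies over $A$.
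\end{Theorem}

Suppose that $O$ is a local ring of $\overline E$. Let $I_E$ be the group of automorphisms of $\overline E$ over $E$ which map $O$ onto itself and induce the identity on $O/m_O$. Let $E^{\un}$ be the field of elements which are separable over $E$ and fixed by $I_E$. For two fields with the same algebraic closure, the definition gives
\begin{equation}\label{eqUn}
E_1\subset E_2^{\un}\ \Longrightarrow\ E_1^{\un}\subset E_2^{\un}.
\end{equation}

\begin{Theorem}\label{ThmSH} (Chapters VIII and X \cite{R})
Suppose that $A$ is a normal local ring of $E$ and that $O$ lies over $A$. Then $O\cap E=A$, and $A^{sh}=O\cap E^{\un}$ is a strict henselization of $A$, with quotient field $E^{\un}$. Two local $A$-algebra homomorphisms from $A^{sh}$ to a local ring are equal if they induce the same map of residue fields. Every strictly henselian local ring which contains $A$ and is dominated by $O$ contains $A^{sh}$.
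\end{Theorem}

\subsection{Valuation Theory}
Suppose that $\nu$ is nontrivial on an algebraically closed field $C$. We write $|\ |$ for the rank one coarsening of $\nu|C$, regarded as a real absolute value. Thus $|f|<1$ implies $\nu(f)>0$, and $\nu(f)\ge0$ implies $|f|\le 1$. We write $f\approx g$ if $|f-g|<|f|$.

The henselization $E^h\subset C$ of a field $E\subset C$, and the word ``immediate'', always refer to $|\ |$. If $|\ |$ is nontrivial on $E$, then $E^h$ is the separable algebraic closure of $E$ in its completion. The transcendence defect $\td(E/F)$ is $\trdeg_FE$, less the rational rank of $|E^\times|/|F^\times|$, less the transcendence degree of the extension of residue fields of $|\ |$. It is nonnegative and additive in towers.

We use the following special cases of the theorems of Kuhlmann.

\begin{Theorem}\label{ThmStab} (Theorem 1.1 \cite{Ku1})
Suppose that $|\ |$ is trivial on $M$ and that $|y_1|,\ldots,|y_s|$ are multiplicatively independent. Then $M(y_1,\ldots,y_s)^h$ has no proper finite immediate extension.
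\end{Theorem}

\begin{Theorem}\label{ThmHR} (Theorem 1.2 \cite{Ku2})
Suppose that $B$ is algebraically closed and that $E/B$ is an immediate function field of transcendence degree one. Then $E^h=B(w)^h$ for some $w\in E$.
\end{Theorem}

\section{Frames and Charts}\label{SecFr}

In this section $B$, $C$ and $C'$ are algebraically closed fields.

\begin{Definition}
A frame of $C$ is a transcendence basis $t=(u_1,\ldots,u_d;x_1,\ldots,x_r)$ of $C$ over $k$ such that the $u_i$ have value zero, their residues are a transcendence basis over $k$ of the residue field of $\nu|C$, and, if $r>0$, some $x_i$ has nonzero value.
\end{Definition}

The values of the $x_i$ are allowed to be rationally dependent. Call $\alpha\in\QQ^r$ positive if $\sum\alpha_i\nu(x_i)>0$. An \emph{admissible cone} is a finitely generated convex cone $\sigma$ which spans $\QQ^r$ and whose nonzero vectors are positive. The positive vectors span $\QQ^r$, so every finite set of positive vectors lies in an admissible cone. In particular, the admissible cones are directed by inclusion.

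Let $T_\sigma(t)$ be the localization of $k(u)[x^\alpha\mid\alpha\in\sigma\cap\ZZ^r]$. It is the local ring of the torus fixed point of a normal toric variety of dimension $r$ over $k(u)$. For $k(t)\subset E\subset C$, let $A_\sigma(t,E)$ be the local ring of $E$ which lies over $T_\sigma(t)$ and is dominated by $\nu$. Set
$$
O(t)=\bigcup_\sigma A_\sigma(t,C).
$$
This is a normal local ring of $C$ which is dominated by $\nu$. It lies over $\bigcup_\sigma T_\sigma(t)$, and hence over $O(t)\cap E$ whenever $k(t)\subset E\subset C$. It is henselian, since monic polynomials over it split into linear factors.

We say that $f\in C^\times$ is a \emph{monomial for $t$} if $f^l/x^\alpha$ is a unit of $O(t)$ for some $l\ge1$ and $\alpha\in\ZZ^r$. Its \emph{exponent} $\alpha/l\in\QQ^r$ is well defined: if $x^\alpha$ is a unit of $O(t)$, then it is a unit of some $T_\sigma(t)$, so $\pm\alpha\in\sigma$ and $\alpha=0$. The monomials form a group. By normality, a monomial of positive value lies in $m_{O(t)}$.

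Suppose that $t'=(u';x')$ is a frame of $C'\subset C$. We write $t'\prec t$ if the $u'_i$ lie in $O(t)$ and the $x'_i$ are monomials for $t$ with linearly independent exponents.

\begin{Lemma}\label{LemEq} Suppose that $t'\prec t$.
\begin{enumerate}
\item[1)] $O(t)$ dominates $O(t')$. Every monomial for $t'$ is a monomial for $t$, and the exponents are related by an injective linear map which preserves values. In particular, $\prec$ is transitive.
\item[2)] If $C'=C$, then $O(t')=O(t)$ and $t\prec t'$. If the two spaces of exponents are identified, then $A_\sigma(t',C)=A_\sigma(t,C)$ for all sufficiently large $\sigma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Nonzero polynomials in $u'$ over $k$ have value zero, so they are units of $O(t)$. Laurent monomials in $x'$ of positive value lie in $O(t)$. Thus $O(t)$ contains every $T_\sigma(t')$, and 1) follows from the normality of $O(t)$.

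Suppose that $C'=C$. Then $x$ and $x'$ have the same length, so the map on exponents is bijective. Write $(x_i')^l=\delta_ix^{\alpha_i}$ with units $\delta_i$ of $O(t)$. Let $\sigma$ be so large that $A=A_\sigma(t,k(t,t'))$ contains the $u'_i$ and the $\delta_i^{\pm1}$. As $A$ is normal, it dominates $T_\sigma(t')$. Each $x^\alpha$ with $0\ne\alpha\in\sigma\cap\ZZ^r$ has a power which is a unit of $A$ times an element of the maximal ideal of $T_\sigma(t')$. Hence this maximal ideal generates an $m_A$-primary ideal. The field $A/m_A$ is algebraic over $k(u')$. By Theorem \ref{ThmZMT}, $A$ lies over $T_\sigma(t')$. Thus $A_\sigma(t',C)=A_\sigma(t,C)$, and 2) follows.
\end{proof}

In the situation of 2) we say that $t$ and $t'$ are \emph{equivalent}. Whenever a frame $t$ of $\overline E$ is under consideration, $I_E$ and $E^{\un}$ are formed with respect to $O(t)$. They depend only on the equivalence class of $t$.

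\begin{Definition}
A frame $t$ of $\overline E$ is a chart of $E$ if $E^{\un}=k(t)^{\un}$.
\end{Definition}

A chart of $E$ need not be contained in $E$.

Suppose that $B\subset C$ have the same residue field with respect to $\nu$, that $t$ is a frame of $B$ and that $y$ is a transcendence basis of $C$ over $B$. Append $y$ to the $x$-part of $t$. If some entry of the result $(t,y)$ has nonzero value, then $(t,y)$ is a frame of $C$, and $t\prec(t,y)$. We will often use the following consequence of Lemma \ref{LemEq}. If $t'\prec t$, and if the entries of $y'$ are monomials for $(t,y)$ whose exponents have linearly independent $y$-components, then $(t',y')\prec(t,y)$.

\begin{Lemma}\label{LemAdj}
Suppose that $t$ is a chart of $N$, that $N$ contains a frame equivalent to $t$, and that $(t,y)$ is a frame as above. Then $(t,y)$ is a chart of $N(y)$.
\end{Lemma}

\begin{proof}
The ring $O(t)$ lies over $A=O(t)\cap N$. If $\tau\in I_{N(y)}$, then $\tau$ and the inclusion are local $A$-algebra homomorphisms $A^{sh}\rightarrow O(t,y)$ which agree on residue fields. They are equal by Theorem \ref{ThmSH}. Hence $N^{\un}\subset N(y)^{\un}$. In the same way $k(t)^{\un}\subset k(t,y)^{\un}$. Since $N^{\un}=k(t)^{\un}$, we get $k(t,y)\subset N(y)^{\un}$ and $N(y)\subset k(t,y)^{\un}$. Now apply (\ref{eqUn}).
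\end{proof}

The next lemma passes from the rank one valuation $|\ |$ to frames.

\begin{Lemma}\label{LemHens}
Suppose that $\nu$ is nontrivial on $C=\overline E$ and that $0\ne f\in E^h$. Then there is a finite set $\Sigma(f)\subset E^\times$ with the following property. If the elements of $\Sigma(f)$ are monomials for a frame $t$ of $C$, then $f$ is a monomial for $t$, and $f\in E_0^{\un}$ for every field $E_0\supset\Sigma(f)$ with $\overline{E_0}=C$.
\end{Lemma}

\begin{proof}
Choose $\lambda\in E^\times$ such that $|\lambda|<|f|$ and $|\lambda|<|f-f'|$ for all conjugates $f'\ne f$ of $f$ over $E$. Choose $a\in E$ with $|f-a|<|\lambda|$, and put $\theta=(f-a)/\lambda$. Then $\theta$ is separable over $E$ and $|\theta|<1$, while its other conjugates $\theta'$ satisfy $|\theta'|>1$. The minimal polynomial of $\theta$ is proportional to $(X-\theta)\prod(1-X/\theta')$. After division by its coefficient of $X$ it becomes
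$$
P=X+\sum_{i\ne1}c_iX^i,\qquad c_i\in E,\quad |c_i|<1.
$$
Let $\Sigma(f)$ consist of $a$, $\lambda$ and the nonzero $c_i$. If these are monomials for $t$, then $\lambda/a$ and the $c_i$ lie in $m_{O(t)}$. As $O(t)$ is henselian, $P$ has a root in $m_{O(t)}$. This root is $\theta$, the only root of absolute value at most one. Hence $f=a(1+\theta\lambda/a)$ is a monomial. Finally, $\theta$ is a simple root of $P\in E_0[X]$ and is its only root in $O(t)$. So $\theta$ is separable over $E_0$ and is fixed by $I_{E_0}$.
\end{proof}

\section{Curves over Perfect Valued Fields}\label{SecCu}

In this section only the absolute value $|\ |$ is used. We suppose that $F$ is a perfect field on which $|\ |$ is nontrivial, that $B=\overline F$, and that $C$ is an algebraically closed immediate extension of $B$ of transcendence degree one. For $w\in C\setminus B$, put
$$
\rad(w)=\inf_{b\in B}|w-b|.
$$
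The infimum is not attained, since $C/B$ is immediate. The completion of $B$ is algebraically closed, so if $\rad(w)=0$ for one $w$, then $B$ is dense in $C$.

Let $D_i$ be the Hasse derivatives, so that $h(w+X)=\sum D_ih(w)X^i$. Suppose that $0\ne h\in B[X]$, and that $s<|w-b|$ for all roots $b$ of $h$. This holds for $s=\rad(w)$, and for slightly larger $s$. From $h(w+X)=h(w)\prod(1+X/(w-b))$ we obtain
\begin{equation}\label{eqDom}
|D_ih(w)|s^i<|h(w)|\mbox{ for }i\ge1,\qquad h(c)\approx h(w)\mbox{ if }|c-w|\le s.
\end{equation}
For nonconstant $h$ it follows that
\begin{equation}\label{eqRad}
\rad(h(w))=\max_{i\ge1}|D_ih(w)|\rad(w)^i.
\end{equation}
Indeed, $\ge$ is (\ref{eqDom}) applied to the polynomials $h-b$, and $\le$ comes from the Taylor expansion of $h(c)-h(w)$ as $|c-w|$ tends to $\rad(w)$.

The ring $B[w]$ is dense in $B(w)^h$, because $1/(w-b)$ has a convergent expansion in powers of $w-c$ when $|w-c|<|w-b|$.

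Part 3) of the following lemma is due to Ax \cite{Ax}.

\begin{Lemma}\label{LemTr}
Suppose that $M$ is perfect and henselian, that $N/M$ is a finite Galois extension with group $G$, and that $\kappa>1$.
\begin{enumerate}
\item[1)] There are $\beta_j,\gamma_j\in N$ of absolute value less than $\kappa$ such that $\sum_j\gamma_j\tau(\beta_j)$ is $1$ for $\tau=1$ and is $0$ for the other $\tau\in G$.
\item[2)] There is $\beta\in N$ of trace one with $|\beta|<\kappa$.
\item[3)] For $a\in N$ there is $c\in M$ with $|c-a|\le\kappa\max_{\tau\in G}|\tau a-a|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Dual bases for the trace form satisfy the equations in 1), and elements of trace one exist. These equations are preserved on taking $p^l$-th roots, which gives the bounds for large $l$. For 3), let $c$ be the trace of $\beta a$. Then $c-a=\sum\tau(\beta)(\tau a-a)$.
\end{proof}

Part 1) of the next proposition is an algebraic version of a theorem of Temkin (Theorem 6.3.1 \cite{T1}). We deduce it from Theorem \ref{ThmHR}. The fact that $e$ is a power of $p$ goes back to Kaplansky \cite{Ka}.

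\begin{Proposition}\label{PropCu}
Suppose that $E\subset C$ is finitely generated over $F$ and that $g\in E\setminus B$. Then there are a finite extension $M\subset E^h$ of $F$, an element $w\in E$, a polynomial $f\in M[X]$ and a power $e\ge1$ of $p$ such that $\lambda=|D_ef(w)|$ is nonzero and
\begin{enumerate}
\item[1)] $E^h=M(w)^h$;
\item[2)] $|g-f(w)|\le\rad(g)=\lambda\rad(w)^e$;
\item[3)] for all $s>\rad(w)$ sufficiently close to $\rad(w)$, we have $|D_if(w)|s^i<\lambda s^e$ for $i\ge 1$, $i\ne e$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The field $M_\infty=B\cap E^h$ is perfect and henselian. The extension $E^hB/E^h$ is Galois with group $\Gal(B/M_\infty)$, and this group acts by isometries.

Suppose that $w\in E$ is a separating element of $E/F$ such that $B(w)$ is dense in $EB$. Then $E^hB=B(w)^h$. This field is also Galois over $M_\infty(w)^h\subset E^h$, with the same group $\Gal(B/M_\infty)$. Hence $E^h=M_\infty(w)^h$. As $E/F$ is finitely generated, 1) then holds for every sufficiently large finite extension $M\subset M_\infty$ of $F$.

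If $\rad(g)=0$, write $g=w^e$, where $e$ is a power of $p$ and $w\in E$ is not a $p$-th power in $E$. Then $w$ is separating and $B$ is dense in $EB$, so all assertions hold with $f=X^e$. From now on we assume that $\rad(g)>0$.

We first construct $w$. By Theorem \ref{ThmHR}, $E^hB=B(w_0)^h$ for some $w_0\in EB$. Let $L$ be the completion of this field, and let $\rho=\rad(w_0)>0$. Consider the Banach algebra of series $\sum a_iX^i$ over $L$ with $|a_i|\rho^i\rightarrow0$, normed by $\max|a_i|\rho^i$. By (\ref{eqDom}), the substitution $w_0\mapsto w_0+X$ extends to an isometric $B$-algebra homomorphism $\Phi$ from $L$ to this algebra. Call $a\in L$ \emph{linear} if
$$
\Phi(a)=a+a_1X+a_2X^2+\cdots\quad\mbox{with}\quad |a_i|\rho^i<|a_1|\rho\mbox{ for all }i\ge2.
$$
This is an open condition on $a$.

\emph{Each conjugate $w_1=\tau w_0$ over $E^h$ is linear, with $|a_1|=1$.} The field $B(w_1)$ is dense in $L$ and $\rad(w_1)=\rho$, so $w_1$ defines a homomorphism $\Phi_1$ in the same way. Put $\phi=\Phi(w_1)-w_1$ and $\psi=\Phi_1(w_0)-w_0$. The norm of $\phi$ is at most the norm $|w_1-b|$ of $\Phi(w_1-b)$, for every $b\in B$. Thus it is at most $\rho$, and the same is true of $\psi$. The identity $\Phi(a)=\Phi_1(a)\circ\phi$ holds on $B[w_1]$, and hence on $L$. For $a=w_0$ it gives $\psi\circ\phi=X$. Extend scalars and rescale so that $\rho=1$. The reductions of $\phi$ and $\psi$ are then polynomials whose composite is $X$. So they have degree one, as asserted.

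\emph{The field $E$ contains a linear element.} Choose a finite Galois extension $N/M_\infty$, with group $G$, such that $w_0\in E^hN$. There is $\theta<1$ such that the terms of degree at least two of all the $\Phi(\tau w_0)$ have norm at most $\theta\rho$. Take $\beta_j,\gamma_j$ as in Lemma \ref{LemTr}, with $\kappa^2\theta<1$. Put $v_j=\sum_{\tau\in G}\tau(\beta_jw_0)\in E^h$, and let $l_j$ be the coefficient of $X$ in $\Phi(v_j)$. Then $\sum\gamma_jv_j=w_0$, so $\sum\gamma_jl_j=1$, and $|l_j|>1/\kappa$ for some $j$. The higher terms of $\Phi(v_j)$ have norm at most $\kappa\theta\rho<\rho/\kappa$. Thus this $v_j$ is linear. As $E$ is dense in $E^h$, there is a linear $w\in E$.

\emph{This $w$ is separating, and $B(w)$ is dense in $L$.} Let $a_1$ be the coefficient of $X$ in $\Phi(w)$. Since $a_1\ne0$, $w$ is not a $p$-th power, so it is separating. Choose $h\in B[X]$ such that $w'=h(w_0)$ satisfies $|w-w'|<|a_1|\rho$. Then $w'$ is linear, and $\rad(w')=|a_1|\rho$ by (\ref{eqRad}). For $s$ slightly larger than $\rho$, $w_0$ is a simple root of $h(X)-w'$, and is its only root in the disc $|X-w_0|\le s$. This disc has a center in $B$, so it contains all conjugates of $w_0$ over $B(w')^h$. Hence $w_0\in B(w')^h$, and $B(w')$ is dense in $L$. Now let $\theta'=|w-w'|/\rad(w')<1$. For all $b\in B$ we have $|(w-b)/(w'-b)-1|\le\theta'$. Thus $|H(w)-H(w')|\le\theta'|H(w')|$ for all $H\in B(X)$. By successive approximation, $B(w)$ is dense in $L$.

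We now construct $f$. Choose $f_0\in B[X]$ with $|g-f_0(w)|<\rad(g)/2$. Apply Lemma \ref{LemTr} 2), with $\kappa=2$, to a finite Galois extension of $M_\infty$ which contains the coefficients of $f_0$. Let $f\in M_\infty[X]$ be the trace of $\beta f_0$. Then $|g-f(w)|<\rad(g)$, so $f$ is nonconstant and $\rad(f(w))=\rad(g)$. Enlarge $M$ to contain the coefficients of $f$. Let $e$ be the largest index at which the maximum in (\ref{eqRad}) is attained for $h=f$. Then 2) and 3) hold.

Finally, let $q$ be the largest power of $p$ dividing $e$. We have $D_{e-q}D_qf=\binom eqD_ef$, and $\binom eq$ is prime to $p$. If $q<e$, then (\ref{eqDom}) for $h=D_qf$ gives $\lambda\rad(w)^e<|D_qf(w)|\rad(w)^q$, contrary to the choice of $e$. So $e=q$.
\end{proof}

\begin{Lemma}\label{LemRoot}
Suppose that $M$ is a finite extension of $F$, $w\in C\setminus B$ and $s_1>\rad(w)$. For all but finitely many $s>s_1$ there is a monic polynomial $Q\in M[X]$ with a simple root $c$ such that $|w-c|<s$, and $|w-c'|>s$ for all other roots $c'$ of $Q$.
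\end{Lemma}

\begin{proof}
Choose $a\in B$ with $|w-a|<s_1$. Suppose that $s>s_1$ is none of the finitely many numbers $|\tau a-a|$, $\tau\in\Gal(B/M^h)$. The $\tau$ with $|\tau a-a|<s$ form an open subgroup $H$. By Lemma \ref{LemTr} 3), the fixed field of $H$ contains an element $c_1$ with $|c_1-a|<s$. For $\tau\notin H$ we have $|\tau c_1-c_1|>s$. Thus the minimal polynomial of $c_1$ over $M^h$ has the stated property. By continuity of roots, so does every sufficiently close monic polynomial of the same degree over $M$.
\end{proof}

\section{Existence of Compatible Charts}\label{SecCh}

In this section we prove the following theorem.

\begin{Theorem}\label{ThmCh}
Suppose that $K_1\subset K_2$ are algebraic function fields over $k$. For $i=1,2$, let $\mathcal E_i$ be a finite set of finite extensions of $K_i$, and let $\Sigma_i$ be a finite subset of $\overline{K_i}^\times$. Then there are frames $t_i$ of $\overline{K_i}$, contained in $K_i$, and finite purely inseparable extensions $K_i'$ of $K_i$ such that
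\begin{enumerate}
\item[1)] $t_1\prec t_2$;
\item[2)] the elements of $\Sigma_i$ are monomials for $t_i$;
\item[3)] for every $E\in\mathcal E_i$, the field $EK_i'$ has a chart which is equivalent to $t_i$.
\end{enumerate}
\end{Theorem}

We will say that a statement holds \emph{for all sufficiently fine frames} of $B$ if there is a finite subset of $B^\times$ such that it holds for every frame of $B$ for which the elements of this subset are monomials.

\begin{Definition}\label{DefAd}
Suppose that $F\subset E$ are algebraic function fields over $k$, and that $y$ is a transcendence basis of $\overline E$ over $\overline F$. We say that $y$ is adapted to $E/F$ if there are a finite extension $N$ of $F$, a finite purely inseparable extension $F_0$ of $F$ and a tuple $y_E$ such that the following holds for all sufficiently fine frames $t$ of $\overline F$. The tuples $(t,y)$ and $(t,y_E)$ are equivalent frames of $\overline E$, and
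\begin{equation}\label{eqAd}
(EF')^{\un}=\bigl(NF'(y_E)\bigr)^{\un}
\end{equation}
for every finite purely inseparable extension $F'$ of $F_0$.
\end{Definition}

If $E/F$ is finite, then the empty tuple is adapted, with $N=E$. The next two lemmas give the other cases that we need. In both of them $F\subset K$ are algebraic function fields over $k$, $B=\overline F$, $C=\overline K$, and $\nu$ is nontrivial on $C$. Their hypotheses imply that $B$ and $C$ have the same residue field for $|\ |$, and hence for $\nu$, and that the tuples $(t,y)$ which occur are frames.

\begin{Lemma}\label{LemAb}
Suppose that $|\ |$ is trivial on $F$, and that $y$ is a transcendence basis of $K/F$ whose absolute values are multiplicatively independent. Then $y$ is adapted to $E/F$ for every finite extension $E$ of $K$. Each element of $C^\times$ is a monomial for $(t,y)$ for all sufficiently fine frames $t$ of $B$.
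\end{Lemma}

\begin{proof}
We start as in \cite{KK1}. The field $\tilde E=EF^{\perf}$ is finite over $F^{\perf}(y)$. So its value group is free of finite rank, and its residue field is finite and separable over $F^{\perf}$. Choose a tuple $y_E$ in $\tilde E$ whose absolute values are a basis of the value group. Lift the residue field to a field $M=F^{\perf}(\eta)\subset\tilde E^h$, with $\eta\neq 0$. Then $\tilde E^h$ is finite and immediate over $M(y_E)^h$, so the two are equal by Theorem \ref{ThmStab}.

A nonzero polynomial in $y_E$ over $B$ has a unique term of largest absolute value. It is therefore a monomial for $(t,y_E)$ as soon as its nonzero coefficients are monomials for $t$. By Lemma \ref{LemHens}, each nonzero element of $B(y_E)^h\supset\tilde E^h$ is a monomial for $(t,y_E)$ for all sufficiently fine $t$. This applies to the entries of $y$. The $y_E$-components of their exponents determine their absolute values, so they are linearly independent. Hence $(t,y)$ and $(t,y_E)$ are equivalent. As $E$ is arbitrary, the last assertion of the lemma follows.

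Apply Lemma \ref{LemHens} over $M(y_E)$ to finitely many nonzero generators of $E/F$, and let $\Sigma'\subset M(y_E)$ be the union of the resulting sets. Apply it over $\tilde E$ to $\eta$, obtaining $\Sigma''\subset\tilde E$. Choose $F_0$ so large that $\Sigma'\subset F_0(\eta,y_E)$ and that $EF_0$ contains $\Sigma''$ and $y_E$. Put $N=F_0(\eta)$. For sufficiently fine $t$, the elements of $\Sigma'\cup\Sigma''$ are monomials. Then $E\subset(NF'(y_E))^{\un}$ and $\eta\in(EF')^{\un}$, and (\ref{eqAd}) follows from (\ref{eqUn}).
\end{proof}

\begin{Lemma}\label{LemIm}
Suppose that $C/B$ is immediate of transcendence degree one, and that $g\in K\setminus B$. Let $\mathcal E$ be a finite set of finite extensions of $K$, and let $\Sigma\subset C^\times$ be finite. Then there is $\rho_0>\rad(g)$ such that, for every $\rho_1>\rad(g)$, all but finitely many $\rho$ with $\rho_1<\rho<\rho_0$ have the following property.

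Suppose that $c\in B$ and $d\in F^{\perf}$ satisfy $|g-c|<|d|=\rho$. Then $y=g-c-d$ is adapted to $E/F$ for every $E\in\mathcal E$, and the elements of $\Sigma$ are monomials for $(t,y)$ for all sufficiently fine frames $t$ of $B$.
\end{Lemma}

\begin{proof}
We may add $K(\Sigma)$ to $\mathcal E$. It then suffices to treat one $E\in\mathcal E$, together with $\Sigma\cap E$. Apply Proposition \ref{PropCu} to $\tilde E=EF^{\perf}$ over $F^{\perf}$, obtaining $M=F^{\perf}(\eta)$ with $\eta\ne0$, and $w$, $f$, $e$, $\lambda$.

As in the previous proof, Lemma \ref{LemHens} gives finite sets $\Sigma'\subset M(w)$, for the generators of $E/F$, and $\Sigma''\subset\tilde E$, for $\eta$. Let $\Theta$ be the set of nonzero elements of
$$
\Sigma'\cup\Sigma''\cup(\Sigma\cap E)\cup\{g-f(w)\}.
$$
We have $\Theta\subset B(w)^h$. Applying Lemma \ref{LemHens} over $B(w)$ to the elements of $\Theta$, we obtain finitely many rational functions of $w$. Let $Z\subset B$ consist of their zeros and poles and of the roots of the nonzero polynomials $D_if$. Choose $s_0>\rad(w)$ such that $s_0<|w-b'|$ for all $b'\in Z$, and such that 3) of Proposition \ref{PropCu} holds for $\rad(w)<s<s_0$. Put $\rho_0=\lambda s_0^e$. The equation $\rho=\lambda s^e$ defines an increasing bijection from the interval $(\rad(w),s_0)$ to $(\rad(g),\rho_0)$.

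By Lemma \ref{LemRoot}, for all but finitely many $\rho\in(\rho_1,\rho_0)$ there is $Q_E\in M[X]$ with a simple root $a$ such that $|w-a|<s$, and $|w-a'|>s$ for its other roots $a'$. Fix such a $\rho$, and let $c$ and $d$ be given. The field $M(a)$ is perfect, so it contains
$$
d_E=\bigl(d/D_ef(a)\bigr)^{1/e}\quad\mbox{and}\quad b=a+d_E.
$$
By (\ref{eqDom}), $|d_E|=s$. Put $y_E=w-b$. Then $y_E\approx-d_E$, and similarly $y\approx-d$.

In the rest of the proof, $t$ is a sufficiently fine frame of $B$. For $b'\in Z$ we have $|b-b'|>s=|y_E|$, so
$$
w-b'=(b-b')\left(1+\frac{y_E}{b-b'}\right)
$$
is a monomial for $(t,y_E)$. By Lemma \ref{LemHens}, so are all elements of $\Theta$.

We next show that $(t,y)$ and $(t,y_E)$ are equivalent. We have
\begin{equation}\label{eqTay}
y=\bigl(g-f(w)\bigr)+\bigl(f(b)-c-d\bigr)+\sum_{i\ge1}D_if(b)y_E^i.
\end{equation}
As $e$ is a power of $p$, (\ref{eqDom}) gives
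$$
D_ef(b)y_E^e\approx D_ef(a)(-d_E)^e=-d\approx y.
$$
By (\ref{eqDom}) and Proposition \ref{PropCu}, the element $g-f(w)$ and the terms of the sum with $i\ne e$ have absolute value less than $\rho$. By subtraction, so does $f(b)-c-d$. Every nonzero term on the right of (\ref{eqTay}) is a monomial for $(t,y_E)$. Hence $y$ is $D_ef(b)y_E^e$ times a unit of $O(t,y_E)$, and the two frames are equivalent. In particular, the elements of $\Sigma\cap E$ are monomials for $(t,y)$.

It remains to prove (\ref{eqAd}). The value group of $F^{\perf}$ is dense in $\RR_{>0}$. Choose $\mu\in F^{\perf}$ such that $s<|\mu|$, and $|\mu|<|w-a'|$ for all roots $a'\ne a$ of $Q_E$. Choose $F_0$ so large that, with $N=F_0(\eta,a)$,
$$
\mu\in F_0,\quad Q_E\in F_0(\eta)[X],\quad d_E\in N,\quad \Sigma'\subset F_0(\eta,w),\quad \Sigma''\cup\{w\}\subset EF_0.
$$
Then $NF'(y_E)=F'(\eta,a,w)$. Lemma \ref{LemHens} gives $E\subset(NF'(y_E))^{\un}$ and $\eta\in(EF')^{\un}$. In particular, $a$ is separable over $EF'$. Suppose that $\tau\in I_{EF'}$. It fixes $w$, $\mu$ and $Q_E$. Since $(w-a)/\mu=y_E/\mu+d_E/\mu$ lies in $O(t,y_E)$, so does $(w-\tau a)/\mu$. Thus $\tau a$ is a root of $Q_E$ with $|w-\tau a|\le|\mu|$, and $\tau a=a$. Hence $F'(\eta,a,w)\subset(EF')^{\un}$, and (\ref{eqAd}) follows from (\ref{eqUn}).
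\end{proof}

We now prove Theorem \ref{ThmCh}, by induction on $\trdeg_kK_2$.

First suppose that $\nu$ is trivial on $K_2$. Then every transcendence basis is a frame with $r=0$, the rings $O(t)$ are fields, and $E^{\un}$ is the separable closure of $E$. Choose $K_i'$ such that all $EK_i'/K_i'$ with $E\in\mathcal E_i$ are separable. A separating transcendence basis of $K_i'/k$ is a chart of each $EK_i'$, and it is equivalent to any transcendence basis $t_i$ of $K_i$.

Now suppose that $\nu$ is nontrivial on $K_2$, and let $|\ |$ be its rank one coarsening on $\overline{K_2}$. On $\overline{K_1}$, this absolute value is either trivial or is the rank one coarsening of $\nu$. We will find algebraic function fields $F_i\subset K_i$, with $F_1\subset F_2$ and $\trdeg_kF_2<\trdeg_kK_2$, and transcendence bases $y_i$ of $\overline{K_i}$ over $B_i=\overline{F_i}$, such that
\begin{enumerate}
\item[a)] $y_1$ is a subtuple of $y_2$;
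\item[b)] $y_i$ is adapted to $E/F_i$ for all $E\in\mathcal E_i$, and the elements of $\Sigma_i$ are monomials for $(t,y_i)$ for all sufficiently fine frames $t$ of $B_i$;
\item[c)] there is a tuple $y_i'$ in $K_i$ such that $(t,y_i')$ is a frame equivalent to $(t,y_i)$ for all sufficiently fine frames $t$ of $B_i$.
\end{enumerate}

\emph{Case 1: $\td(K_2/k)=0$.} Let $F_i$ be generated over $k$ by lifts to $K_i$ of a transcendence basis of the residue field of $|\ |$ on $K_i$. Let $y_i=y_i'$ be a tuple in $K_i$ whose absolute values are a basis of $|K_i^\times|\otimes\QQ$. We make the choices for $K_2$ so that they extend those for $K_1$. Then b) follows from Lemma \ref{LemAb}, or is trivial if $y_i$ is empty.

\emph{Case 2: $\td(K_2/K_1)>0$.} Choose a maximal family $T$ in $K_2$ consisting of lifts of algebraically independent residues, and of elements with independent absolute values, over $K_1$. Extend $T$ to a transcendence basis of $K_2/K_1$. Let $g$ be one of the added elements, and let $F_2$ be generated over $K_1$ by the rest of the basis. Then $\overline{K_2}/B_2$ is immediate of transcendence degree one. Put $F_1=K_1$, and let $y_1$ be empty.

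The value group of $F_2^{\perf}$ is dense. So we can choose $d\in F_2^{\perf}$ such that $\rho=|d|$ satisfies the conclusion of Lemma \ref{LemIm} for $\mathcal E_2$ and $\Sigma_2$, and also that of Lemma \ref{LemRoot} for $M=F_2^{\perf}$, $w=g$ and $s=\rho$. Let $Q$ and $c$ be given by Lemma \ref{LemRoot}, and put $y_2=g-c-d$. Then a) and b) hold. We have
\begin{equation}\label{eqQ}
Q(g-d)=y_2\prod_{c'\ne c}(y_2+c-c'),\qquad |c-c'|>\rho=|y_2|,
\end{equation}
where the product is over the other roots of $Q$, with multiplicity. For sufficiently fine $t$, this is a monomial for $(t,y_2)$ whose exponent has $y_2$-component one. For a large power $q$ of $p$, the element $y_2'=Q(g-d)^q$ lies in $F_2(g)$. This proves c).

\emph{Case 3: $\td(K_2/K_1)=0$ and $\td(K_1/k)>0$.} As in Case 2, choose $F_1\subset K_1$ such that $\overline{K_1}/B_1$ is immediate of transcendence degree one, and choose $g\in K_1\setminus B_1$. The family $T$ of Case 2 is now a transcendence basis of $K_2/K_1$. Put $F_2=F_1(T)$. Then $\td(B_2/B_1)=0$, and $\overline{K_2}/B_2$ is immediate with transcendence basis $g$.

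The number $\rad(g)$ is the same over $B_1$ and over $B_2$. Otherwise there is $a\in B_2$ with $|g-a|<|g-b|$ for all $b\in B_1$. Given $b\in B_1$, choose $c\in B_1$ with $|g-c|<|g-b|$. Then $a-b\approx c-b$. Thus $B_1(a)/B_1$ is immediate and transcendental, which contradicts $\td(B_2/B_1)=0$.

We can therefore choose $d\in F_1^{\perf}$ such that $\rho=|d|$ satisfies the conclusion of Lemma \ref{LemIm} for both $K_1/F_1$ and $K_2/F_2$, and that of Lemma \ref{LemRoot} for $M=F_1^{\perf}$, $w=g$ and $s=\rho$. With the resulting $Q$ and $c$, put $y_1=y_2=g-c-d$. Then a) and b) hold. By (\ref{eqQ}), c) holds with $y_1'=y_2'=Q(g-d)^q\in F_1(g)$.

We now complete the induction. For each $E\in\mathcal E_i$, Definition \ref{DefAd} provides $N=N_E$, $F_0$ and $y_E$. We may take the same field $F_0=F_{0,i}$ for all $E\in\mathcal E_i$, and assume that $F_{0,i}\subset N_E$. Apply the inductive hypothesis to $F_1\subset F_2$, to the fields $N_E$, and to the finite subsets of $B_i^\times$ which express ``sufficiently fine'' in b), c) and Definition \ref{DefAd}. We obtain frames $t_1^\flat\prec t_2^\flat$, with $t_i^\flat$ in $F_i$, and finite purely inseparable extensions $F_i'$ of $F_i$. Replacing $F_i'$ with $F_i'F_{0,i}$ does not change the fields $N_EF_i'$, so we may assume that $F_{0,i}\subset F_i'$. Put
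$$
t_i=(t_i^\flat,y_i'),\qquad K_i'=K_iF_i'.
$$
Conclusions 1) and 2) follow from a), b) and c). For $E\in\mathcal E_i$, let $t_E$ be a chart of $N_EF_i'$ which is equivalent to $t_i^\flat$. The frame $(t_E,y_E)$ is equivalent to $(t_i^\flat,y_E)$, and hence to $t_i$. It is a chart of $N_EF_i'(y_E)$ by Lemma \ref{LemAdj}. By (\ref{eqAd}), it is a chart of $EF_i'=EK_i'$. This proves Theorem \ref{ThmCh}.

\section{Inseparable Local Monomialization}\label{SecMon}

In this section we prove the results stated in the introduction.

\subsection{Bases over $\ZZ[1/p]$}

\begin{Lemma}\label{LemBas}
Let $\Lambda=\ZZ[1/p]^n$, and let $\nu$ be a nonzero linear map from $\QQ^n$ to an ordered $\QQ$-vector space. Call $\alpha$ positive if $\nu(\alpha)>0$. Let $P$ be a finite set of positive vectors.
\begin{enumerate}
\item[1)] $\Lambda$ has a basis $\gamma_1,\ldots,\gamma_n$ of positive vectors whose cone contains $P$.
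\item[2)] Suppose that $\nu$ is real valued, and that $\Lambda_1\subset\QQ^n$ is a free $\ZZ[1/p]$-module of rank $m$ on which $\nu$ is not zero. Then the basis in 1) can be chosen so that
$$
\gamma_1,\ \ldots,\ \gamma_{m-1},\ \gamma_m+\cdots+\gamma_n
$$
are positive rational multiples of the members of a basis of $\Lambda_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first construct a basis as in 2). Let $W\subset\RR^n$ be the real span of $\Lambda_1$. By the theory of elementary divisors, $\Lambda$ has a basis $b_1,\ldots,b_n$ such that $q_1b_1,\ldots,q_mb_m$ is a basis of $\Lambda_1$, with positive rational $q_i$. Choose a positive integer $l$ such that all $lq_i/q_j$ are integers. Let $G$ be the group generated by the transvections
$$
b_i\mapsto b_i+ab_j,\qquad a\in l\ZZ[1/p],\quad i\ne j,\quad j\le m\mbox{ if }i\le m.
$$
It preserves $\Lambda$ and $\Lambda_1$. As $l\ZZ[1/p]$ is dense in $\RR$, the closure $\overline G$ of $G$ contains these transvections for all real $a$. So $\overline G$ is the group of all automorphisms of $\RR^n$ which preserve $W$ and have determinant one on $W$ and on $\RR^n/W$.

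Choose a complement $Y$ of $W$ inside the kernel of $\nu$ on $\RR^n$. The projection of $P$ to $W$ along $Y$ consists of positive vectors. Taking a large simplex in the hyperplane $\nu=1$ of $W$, we find a basis $\beta_1,\ldots,\beta_m$ of $W$, consisting of positive vectors, whose cone contains this projection in its interior. Rescale it to have determinant $\pm1$ with respect to $b_1,\ldots,b_m$. Choose $v_m,\ldots,v_n$ which span $Y$ and have sum zero. For a real number $c>0$, put
$$
\gamma_i=\beta_i\ \ (i<m),\qquad\gamma_j=\frac{\beta_m}{n-m+1}+cv_j\ \ (m\le j\le n).
$$
These positive vectors are a basis of $\RR^n$, and $\gamma_m+\cdots+\gamma_n=\beta_m$. An element of $P$ can be written as $\sum a_i\beta_i+\sum c_jv_j$, with $a_i>0$ and $\sum c_j=0$. It equals
$$
\sum_{i<m}a_i\gamma_i+\sum_{j\ge m}(a_m+c_j/c)\gamma_j.
$$
So for large $c$, the set $P$ lies in the interior of the cone of the $\gamma_j$. If $n>m$, choose such a $c$ for which the determinant of $\gamma_{m+1},\ldots,\gamma_n$ with respect to $b_{m+1},\ldots,b_n$, modulo $W$, is a unit of $\ZZ[1/p]$.

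After multiplying $b_1$ by a sign and, if $n>m$, multiplying $b_n$ by this unit, the basis $(\beta_1,\ldots,\beta_m,\gamma_{m+1},\ldots,\gamma_n)$ is the image of $(b_1,\ldots,b_n)$ under an element of $\overline G$. Replace this element with a nearby element of $G$, and redefine $\gamma_i=\beta_i$ for $i<m$ and $\gamma_m=\beta_m-\gamma_{m+1}-\cdots-\gamma_n$. The strict inequalities are preserved. Now the $\gamma_j$ are a basis of $\Lambda$ and the $q_i\beta_i$ are a basis of $\Lambda_1$, as required.

We prove 1) by induction on the rank of the ordered group $\nu(\QQ^n)$. In rank one, use the above construction with $\Lambda_1=\Lambda$. In higher rank, let $U\subset\QQ^n$ be the preimage of the smallest nonzero convex subgroup. Apply the inductive hypothesis to $\Lambda/(\Lambda\cap U)$ and the image of $P\setminus U$, and lift the resulting basis to vectors $\gamma_j\in\Lambda$. Each $\alpha\in P\setminus U$ is $\sum a_j\gamma_j+\alpha'$, with $a_j\ge0$ not all zero and $\alpha'\in U$. Subtracting from all $\gamma_j$ a large multiple of a positive vector of $\Lambda\cap U$, we make every $\alpha'$ positive, while the $\gamma_j$ remain positive. By the rank one case, we can complete the $\gamma_j$ with a positive basis of $\Lambda\cap U$ whose cone contains $P\cap U$ and the $\alpha'$.
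\end{proof}

\subsection{Toric and regular models}
In the next three lemmas, $E$ is an algebraic function field over $k$ which contains a frame $t=(u;x)$ of $\overline E$, and which has a chart $t'=(u';x'_1,\ldots,x'_r)$ equivalent to $t$. We write exponents with respect to $t'$, and put $O=O(t)$. The rings $A_\sigma=A_\sigma(t,E)$ are normal algebraic local rings of dimension $r$, and their union is $O\cap E$.

\begin{Lemma}\label{LemTor}
There are $z_1,\ldots,z_r\in E$ such that the $z_i/x_i'$ are units of $O$, and such that the following holds for all sufficiently large $\sigma$. The rings $A_\sigma$ and $T_\sigma(t')$ have the same strict henselization, and the maximal ideal of $A_\sigma$ is generated by Laurent monomials in $z$.
\end{Lemma}

\begin{proof}
By Lemma \ref{LemEq}, for large $\sigma$ the ring $O_\sigma=A_\sigma(t,\overline E)$ lies over both $A_\sigma$ and $T_\sigma(t')$. Let $H_\sigma$ and $H'_\sigma$ be their strict henselizations in $O_\sigma$. By Theorem \ref{ThmSH} these rings increase with $\sigma$, and their unions are $O\cap E^{\un}$ and $O\cap k(t')^{\un}$, which are equal. So for large $\sigma$ we have $k(t')\subset\QF(H_\sigma)$ and $E\subset\QF(H'_\sigma)$. By Theorem \ref{ThmSH} and (\ref{eqUn}), applied with $O_\sigma$ in place of $O$, we conclude that $H_\sigma=H'_\sigma$.

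Write $(x_i')^l=\delta_ix^{\alpha_i}$ with units $\delta_i$ of $O$, and fix a large $\sigma_0$ for which the $\delta_i$ are units of $H_{\sigma_0}$. The map $A_{\sigma_0}\rightarrow H_{\sigma_0}$ is faithfully flat and ind-\'etale, so pullback of Weil divisors preserves multiplicities and is injective on divisor classes. Hence the divisor of $x^{\alpha_i}\in E$ on $A_{\sigma_0}$ is $l$ times a divisor whose pullback is the divisor of $x_i'$. That divisor is therefore the divisor of some $z_i\in E$, and $z_i/x_i'$ is a unit of $H_{\sigma_0}$.

For $\sigma\supset\sigma_0$, the maximal ideal of $H_\sigma=H'_\sigma$ is generated by the $z^\alpha$ with $0\ne\alpha\in\sigma\cap\ZZ^r$. They lie in $H_\sigma\cap E=A_\sigma$. By faithful flatness they generate the maximal ideal of $A_\sigma$.
\end{proof}

\begin{Lemma}\label{LemReg}
Suppose that $A=A_\sigma$ is as in Lemma \ref{LemTor}, and that $m_A$ is generated by the $z^\alpha$ with $\alpha$ in a finite set $P$. Let $\gamma_1,\ldots,\gamma_r$ be a basis of $\ZZ[1/p]^r$ of positive vectors whose cone contains $P$. Then for every sufficiently large power $q$ of $p$, the localization $A'$ of $A[z^{\gamma_1/q},\ldots,z^{\gamma_r/q}]$ is regular, with regular parameters $z^{\gamma_i/q}$. It is dominated by $O$, and $\QF(A')$ is finite and purely inseparable over $E$.
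\end{Lemma}

\begin{proof}
For large $q$, each $\alpha\in P$ is a nonzero combination of the $\gamma_i/q$ with nonnegative integer coefficients. The ideal generated by the $z^{\gamma_i/q}$ then contains $m_A$, and its elements have positive value. So it is $m_{A'}$, and $A'/m_{A'}=A/m_A$. By (\ref{eqDim}), $\dim A'=r$, so $A'$ is regular. The last assertions are clear.
\end{proof}

Suppose that $f\in E$ is a monomial, so that $f^l/z^\alpha$ is a unit of $O$ for some $l$ and $\alpha$. If $\sigma$ is so large that this is a unit of $A$, we say that $A$ \emph{displays} $f$. By unique factorization, $f$ is then a unit of $A'$ times a Laurent monomial in the parameters of $A'$.

\begin{Lemma}\label{LemIn}
Suppose that $a\in E$, that $\nu(a)\ge0$, and that $a$ and $1+a$ are monomials. Then $a\in O$.
\end{Lemma}

\begin{proof}
If $r=0$, then $O=\overline E$. Otherwise choose $A$ which displays $a$ and $1+a$, and construct $A'$ by Lemmas \ref{LemBas} and \ref{LemReg}. Write $a=\delta M_1/M_2$, where $\delta$ is a unit and $M_1$, $M_2$ are coprime monomials in the parameters of $A'$. Suppose that $M_2\ne1$. Then $M_1\ne1$, since $\nu(a)\ge0$. So $M_2(1+a)=M_2+\delta M_1$ is a nonunit of $A'$ which is divisible by none of the parameters. This is impossible, because it is a unit times a Laurent monomial. Thus $a\in A'\subset O$.
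\end{proof}

\subsection{Proofs of the theorems over a perfect field}
We now prove Theorems \ref{ThmA} and \ref{ThmB}. Let $\Omega$ be an algebraic closure of $K^*$, and extend $\nu$ to $\Omega$. Write $R$ as the localization of a $k$-algebra generated by finitely many elements $a\notin k$. Let $\Sigma_1$ consist of these $a$, the $1+a$, and the prescribed elements of $K$. Define $\Sigma_2$ in the same way for $S$ and $K^*$. Apply Theorem \ref{ThmCh} with $K_1=K$, $K_2=K^*$ and $\mathcal E_i=\{K_i\}$.

Lemma \ref{LemTor} gives elements $z_1,\ldots,z_m$ of $K_1'$ and $z_1^*,\ldots,z_n^*$ of $K_2'$. Since $t_1\prec t_2$, we have $O(t_1)\subset O(t_2)$ and an injective map $\iota:\QQ^m\rightarrow\QQ^n$ of exponents, which preserves values. By Lemma \ref{LemIn}, $R\subset O(t_1)$ and $S\subset O(t_2)$.

Choose a local ring $A$ of $K_1'$, as in Lemma \ref{LemTor}, which contains $R$ and displays the elements of $\Sigma_1$. Let $q_0$ be a power of $p$ such that $(K_1')^{q_0}\subset K$. Then choose such a local ring $A^*$ of $K_2'$ which contains $S$ and $A^{q_0}$, and which displays the elements of $\Sigma_2$ and the $z_i^{q_0}$. This is possible because $A^{q_0}\subset O(t_2)\cap K_2'$ is the localization of a finitely generated $k$-algebra. Let $P\subset\ZZ^m$ and $P^*\subset\ZZ^n$ be finite sets of exponents of generators of $m_A$ and $m_{A^*}$.

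By Lemma \ref{LemBas} 1), there is a positive basis $\beta_1,\ldots,\beta_m$ of $\ZZ[1/p]^m$ whose cone contains $P$. There is then a positive basis $\gamma_1,\ldots,\gamma_n$ of $\ZZ[1/p]^n$ whose cone contains $P^*$ and the $\iota(\beta_i)$. If $m$ or $n$ is zero, the corresponding basis is empty.

If $\nu$ has rank one and $m>0$, we choose the bases differently. Apply Lemma \ref{LemBas} 2) to $P^*\cup\iota(P)$ and $\Lambda_1=\iota(\ZZ[1/p]^m)$. We obtain the $\gamma_j$, and a basis $\beta_i$ of $\ZZ[1/p]^m$ such that
\begin{equation}\label{eqRows}
\iota(\beta_i)\in\QQ_{>0}\,\gamma_i\ \ (i<m),\qquad\iota(\beta_m)\in\QQ_{>0}\,(\gamma_m+\cdots+\gamma_n).
\end{equation}
The cone of the $\iota(\beta_i)$ is the intersection of $\iota(\QQ^m)$ with the cone of the $\gamma_j$. So the cone of the $\beta_i$ again contains $P$.

For a large power $q$ of $p$, Lemma \ref{LemReg} gives regular local rings $R'\supset A$, with parameters $x_i=z^{\beta_i/q}$, and $S_0\supset A^*$, with parameters $(z^*)^{\gamma_j/q}$. As $A^*$ displays the $z_i^{q_0}$ and $\iota(\beta_i)$ lies in the cone of the $\gamma_j$, a positive power of $x_i$ is a unit of $S_0$ times a monomial in the parameters of $S_0$. So $x_i$ is integral over $S_0$. It is also purely inseparable over $\QF(S_0)$, and $S_0$ is normal. Hence for a large power $q'\ge q_0$ of $p$, the ring
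$$
S'=S_0^{1/q'}
$$
contains $A$ and the $x_i$. Both $R'$ and $S'$ are dominated by $\nu$, so $S'$ dominates $R'$.

Since $k$ is perfect, $S'$ is a regular algebraic local ring of a finite purely inseparable extension of $K^*$. It has regular parameters $y_j=(z^*)^{\gamma_j/(qq')}$. By unique factorization we have equations (\ref{eqMon}), in which the $i$-th row of $(a_{ij})$ is a positive multiple of the vector of coordinates of $\iota(\beta_i)$ in the basis $\gamma_j$. The matrix has rank $m$, because $\iota$ is injective. The prescribed elements are displayed by $A$ and $A^*$, so they have the required form. This proves Theorem \ref{ThmA}.

In rank one, (\ref{eqRows}) gives (\ref{eqDiag}). The $x_i$ are then a regular sequence in $S'$, so $S'$ is flat over $R'$. If $K^*/K$ is finite, then $t_1$ and $t_2$ are frames of the same field, so $m=n$. The ring $S'$ then lies over $R'$ by (\ref{eqDim}) and Theorem \ref{ThmZMT}. This proves Theorem \ref{ThmB}.

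\vskip .1truein

To prove Theorem \ref{ThmC}, apply Theorem \ref{ThmCh} with $K_1=K_2=K$, with $\mathcal E_i=\{K,L_1,\ldots,L_s\}$, and with $\Sigma_1=\Sigma_2$ defined from $R$ as above. Put $K'=K_1'$ and $A=A_\sigma(t_1,K')$. For large $\sigma$, $A$ dominates $R$ by Lemma \ref{LemIn}. The local rings in the statement are $A$ and the $A_\sigma(t_1,L_jK')$, and Lemma \ref{LemTor} applies to all of them.

\vskip .1truein

To prove Corollary \ref{CorD}, let $\nu$ be a valuation with a center on $X$, and apply Theorem \ref{ThmA} to the local rings of its centers on $Y$ and $X$. As $k$ is perfect, regular parameters have independent differentials. So $R'\rightarrow S'$ and the equations (\ref{eqMon}) extend to a diagram of affine varieties of the stated kind. The valuations which have a center on its upper left corner form an open neighborhood of $\nu$ in the Zariski--Riemann space of $X$. This space is quasi-compact, so finitely many such neighborhoods cover it.

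\subsection{Arbitrary ground fields}
We now establish Theorems \ref{ThmA} and \ref{ThmB} when $k$ is not perfect. Apply them over $k^{\perf}$ to the localizations of $R[k^{\perf}]$ and $S[k^{\perf}]$, obtaining $R''\rightarrow S''$. Write $R''$ and $S''$ as localizations of finitely generated $k^{\perf}$-algebras. We include among their generators those of $R$ and $S$ respectively, the regular parameters, and the units which occur in the conclusions, with their inverses. We also include the generators of $R''$ among those of $S''$.

Let $k'\subset k^{\perf}$ be a finite extension of $k$ over which the two ideals of relations are defined. Let $R'\subset S'$ be the localizations of the $k'$-algebras with the same generators. Then $R''=R'\otimes_{k'}k^{\perf}$ is integral and faithfully flat over $R'$. So $\dim R'=m$, and the $x_i$ generate $m_{R'}$. The same argument applies to $S'$. The fields $\QF(R')$ and $\QF(S')$ are finite and purely inseparable over $K$ and $K^*$, and all of the equations hold in $R'$ and $S'$. The last assertions of Theorem \ref{ThmB} follow from (\ref{eqDiag}) as before.

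\section{Two Examples}\label{SecEx}

The counterexample of \cite{C4} is the extension $k[u,v]_{(u,v)}\rightarrow k[x,y]_{(x,y)}$ given by
$$
u=x^p(1+y),\qquad v=y^p+x,
$$
with a certain valuation for which $\nu(x)=1$ and $\nu(y)=1/p$. One $p$-th root on each side is enough to monomialize it. Put
$$
y_1=y^{1/p},\qquad x_1=x/y_1^{p^2-1},\qquad u_1=u^{1/p},\qquad v_1=v-u_1.
$$
Then $\nu(x_1)=\nu(y_1)=1/p^2>0$, and
$$
u_1=(1+y_1)\,x_1y_1^{p^2-1},\qquad v_1=(1-x_1)\,y_1^{p^2}.
$$
So $k[u_1,v_1]_{(u_1,v_1)}\rightarrow k[x_1,y_1]_{(x_1,y_1)}$ is an inseparable local monomialization.

We finally show that Theorem \ref{ThmB} fails in rank two. Let $\ell\ne p$ be a prime. Let $K^*=k(x,y)$ and $K=k(u,v)$, where $u=x^\ell$ and $v=xy^\ell$. Let $\nu$ be the monomial valuation with $\nu(x)=(0,1)$ and $\nu(y)=(1,0)$, in the lexicographic order. Take $R=k[u,v]_{(u,v)}$ and $S=k[x,y]_{(x,y)}$, and prescribe the elements $u,v$ and $x,y$. Let $\Gamma\subset\Gamma^*=\ZZ[1/p]^2$ be the value groups of the perfect closures of $K$ and $K^*$. The quotient $\Gamma^*/\Gamma$ is cyclic of order $\ell^2$, and the image in it of the convex subgroup $\Delta=0\times\ZZ[1/p]$ has order $\ell$.

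Suppose that the conclusion of Theorem \ref{ThmB} holds, so that $x_i=\delta_iy_i^{e_i}$ for $i=1,2$. Then the $\nu(y_i)$ are a positive $\ZZ[1/p]$-basis of $\Gamma^*$, and the $e_i\nu(y_i)$ are a basis of $\Gamma$. Since $x\in S'$ is a unit times a monomial, one of the $\nu(y_i)$ lies in $\Delta$, and so generates $\Delta$. The image of $\Delta$ is then a direct summand of $\Gamma^*/\Gamma$, which is impossible.

\end{document}
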